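\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{req}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\tK}{\widetilde K}
\newcommand{\tM}{\widetilde M}
\newcommand{\tY}{\widetilde Y}
\newcommand{\ot}{\otimes^{\mathrm L}}
\newcommand{\SBim}{\mathrm{SBim}}
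\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HY}{\mathrm{HY}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

\title[Hochschild homology of the Khovanov--Kuperberg algebras]{Hochschild homology of the Khovanov--Kuperberg algebras and the isospectral Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We compute the Hochschild homology of the Khovanov--Kuperberg algebras $K^\epsilon$ in every degree. The same formula holds for the $\sll_N$ web algebras, and for all cyclotomic KLR algebras of finite type $A$ over $\CC$.

Robert \cite{Rob} determined the Grothendieck group of $K^\epsilon$ by viewing $\HH_0(K^\epsilon)$ as a space of foams in a solid torus, and he asked for the higher groups. Degree $0$ is now well understood \cite{MPT,BHLW,SVV}. For $\sll_2$, Przytycki \cite{Prz} and Rozansky \cite{Roz} related the higher groups to the Khovanov homology of torus links, and Rozansky conjectured a presentation of the cohomology ring. For $\sll_3$ we know of no computation or conjectural formula beyond the few commutative $K^\epsilon$.

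The answer involves one commutative ring, defined by colorings. Let $\lambda=(\lambda_1\geq\dots\geq\lambda_N>0)$ be a partition of $n$. Let $Z=\CC[c_1,\dots,c_N]$, with fraction field $F$. A \emph{coloring} is a map $\kappa:\{1,\dots,n\}\to\{1,\dots,N\}$ taking each value $r$ exactly $\lambda_r$ times. Write $\mathbf x=(x_1,\dots,x_n)$ and $\mathbf y=(y_1,\dots,y_n)$, and consider
\[
\ev:\CC[\mathbf x,\mathbf y]\longrightarrow\prod_\kappa F[\mathbf y],\qquad x_i\mapsto (c_{\kappa(i)})_\kappa,\quad y_i\mapsto y_i .
\]
Let $\Delta_\lambda=\det(x_i^{r-1}y_i^{s})$, where $1\leq i\leq n$ indexes the rows and the pairs $(r,s)$ with $0\leq s<\lambda_r$ index the columns. If $\Delta$ is alternating for the diagonal action of $\Sy_n$, then $\ev(\Delta_\lambda)$ divides $\ev(\Delta)$ (lemma~\ref{lem:ring}). Let $\tM_\lambda$ be the $Z$-algebra generated by the image of $\ev$ and all the quotients $\ev(\Delta)/\ev(\Delta_\lambda)$. Put
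\[
M_\lambda=\tM_\lambda/(c_1,\dots,c_N),\qquad
Y_\lambda=\bigl(M_\lambda\otimes\Lambda[\xi_1,\dots,\xi_n],\ d\xi_i=y_i\bigr).
\]
The pair ($q$-degree, cohomological degree) is $(2,0)$ for $x_i$ and $c_r$, it is $(-2,2)$ for $y_i$, and it is $(-2,1)$ for $\xi_i$. The Koszul complex $Y_\lambda$ is finite dimensional in each cohomological degree, and $\Sy_n$ acts on it. For a composition $J$ of $n$, let $e_J$ be the antisymmetrizing idempotent of the Young subgroup $\Sy_J$. Finally let $d_\lambda=\sum_r(r-1)\lambda_r$.

We denote by $K_\lambda^J$ the cyclotomic KLR algebra with highest weight $\omega_{\lambda_1}+\dots+\omega_{\lambda_N}$ and weight $J$. Up to Morita equivalence, $K^\epsilon$ is the case $\lambda=(k,k,k)$, with $J$ obtained from $\epsilon$ by writing $1$ for $+$ and $2$ for $-$. The $\sll_N$ web algebras are the case $\lambda=(k^N)$.

\begin{mainthm}
Let $\lambda$ be a partition of $n$, and let $K=K_\lambda^{(1,\dots,1)}$.
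\begin{enumerate}[\upshape(1)]
\item For every composition $J$ of $n$ and every $i\geq0$, there is a graded isomorphism
\[
\HH_i(K^J_\lambda)^*\simeq e_J\,H^i(Y_\lambda)\{-2d_\lambda\}.
\]
\item The $y$-ified Hochschild cohomology $\HY^*(K)$ (definition~\ref{dfn:HY}) is isomorphic to $M_\lambda$ as a bigraded algebra.
\item The algebra $\HH^*(K)$ has a finite multiplicative filtration with associated graded algebra $H^*(Y_\lambda)$. It is finitely generated, of Krull dimension $n-\lambda_1$.
\end{enumerate}
\end{mainthm}

We shall see that $M_\lambda$ is the ring of functions on Haiman's isospectral Hilbert scheme over a Lagrangian cell. It is free of rank $n!$ over a polynomial ring, and the fiber at the origin is the Garsia--Haiman ring. So part~(2) realizes every Macdonald polynomial $\widetilde H_\lambda$ in Hochschild cohomology. Part~(1) gives the exact rate of growth of the groups Robert asked about. If $\epsilon$ has $a$ signs of one kind and $b\leq a$ of the other, then $\sum_i\dim\HH_i(K^\epsilon)\,t^i$ is a rational function whose pole at $t=1$ has order
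\[
\tfrac23(a-b)+\lfloor\tfrac32 b\rfloor .
\]

\subsubsection*{Plan of the proof and of the paper}
Soergel bimodules act on projective $K$-modules (section~\ref{sec:algebras}), so their Hochschild complex acts on that of $K$. By theorems of Gorsky--Hogancamp--Wedrich \cite{GHW} and Ho--Li \cite{HL}, the former complex is quasi-isomorphic to a small explicit algebra $A$ (section~\ref{sec:trace}). We show that an $A$-module is determined by two opposite triangularity conditions and a central character. The Hochschild complex of $K$ satisfies these conditions (section~\ref{sec:foamside}), and so does the dual of $Y_\lambda$ (section~\ref{sec:model}), by Haiman's theorem. To control the product, we work throughout with the deformation of $K$ over $Z$.

Several ideas are borrowed. The two triangularities are those by which Haiman \cite{Hai01} recognized Macdonald polynomials; see also \cite{BF}. The resolution in section~\ref{sec:foamside} is a version of Rozansky's projector \cite{Roz}. Gorsky, Negu\c t and Rasmussen \cite{GNR} predicted that such projectors correspond to charts of Hilbert schemes, and Abel and Hogancamp \cite{AH} computed the triply graded homology of the one-column projector. The variables $y_i$ come from the $y$-ification of \cite{GH}. Their use in passing from $A$ to the Hilbert scheme was suggested in \cite{GHW} and carried out, in $2$-periodic form, in \cite{HL}.

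\section{The Khovanov--Kuperberg algebras and their relatives}\label{sec:algebras}

\subsection{Conventions}
The ground field is $\CC$. Everything has a $q$-grading, and $\{d\}$ raises degrees by $d$. In a graded category, $\Hom$ contains the morphisms of all degrees. Complexes also have a cohomological degree, and $\HH_i$ sits in degree $-i$. We write $V^*$ and $V^\vee$ for the graded duals over $\CC$ and over $Z$.

Let $S^\nu$ be the irreducible representation of $\Sy_n$ attached to $\nu$, with $S^{(n)}$ trivial. The \emph{types} of a representation are the $\nu$ such that $S^\nu$ occurs in it. We write $\unlhd$ for the dominance order and $\nu'$ for the transpose. Recall that $e_\mu S^\nu\neq0$ if and only if $\nu\unlhd\mu'$, and that $\dim e_{\nu'}S^\nu=1$.

From now on $\lambda$ is fixed and often omitted from the notation. We put
\[
e=e_{\lambda'},
\]
so that $e$ detects exactly the types $\nu\unlhd\lambda$. We denote by $\mathbf c\in Z^n$ the point with $\lambda_r$ consecutive coordinates equal to $c_r$, for $r=1,\dots,N$.

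Let $R=\CC[\mathbf x]$, and let $\SBim$ be the monoidal category of Soergel bimodules for $\Sy_n$, with $\End(\one)=R$. Its objects have duals, and its Grothendieck ring is the Hecke algebra. We write $B_i$ and $B_J$ for the indecomposable objects attached to the simple transposition $s_i$ and to the longest element of $\Sy_J$.

\subsection{Two families of algebras}
For an admissible sequence of signs $\epsilon$, the algebra $K^\epsilon$ is the direct sum of the spaces of $\sll_3$ foams between non-elliptic $\epsilon$-webs \cite{Rob,MPT}. The universal foams of \cite{MV}, in which a dot $X$ satisfies $\prod_{r=1}^3(X-c_r)=0$, give a deformation $\tK^\epsilon$ over $Z$. Let $\lambda=(k,k,k)$, and let $J$ be a composition of $3k$. If a part of $J$ exceeds $3$, we put $\tK^J=0$. Otherwise we put $\tK^J=\tK^\epsilon$, where $\epsilon$ is obtained from $J$ by writing $+$ for $1$, writing $-$ for $2$, and erasing the $3$'s.

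For arbitrary $\lambda$, we view $\lambda'$ and $J$ as weights of $\sll_{n+1}$ by appending zeros. Then $\lambda'=\omega_{\lambda_1}+\dots+\omega_{\lambda_N}$. We let $\tK^J$ be the cyclotomic KLR algebra over $Z$ with highest weight $\lambda'$ and weight $J$, whose cyclotomic polynomial at the node $i$ is $\prod_{\lambda_r=i}(X-c_r)$. It is zero if $J$ is not a weight of the corresponding representation.

In both cases we put $K^J=\tK^J/(c_1,\dots,c_N)$. For $\lambda=(k,k,k)$ the two definitions of $K^J$ are graded Morita equivalent \cite{MPT}, and for $\lambda=(k^N)$ the second one gives the $\sll_N$ web algebras \cite{Mac}. In general it gives the blocks of degenerate cyclotomic Hecke algebras with integral parameters \cite{BK}.

\subsection{Just enough about their structure}
Let $\cC^J$ be the category of finitely generated graded projective right $\tK^J$-modules. We drop $J$ when $J=(1,\dots,1)$. The next proposition collects known facts. Nothing else about the algebras is used in the proof of the main theorem.

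\begin{prop}\label{prop:W}
In both families, $\tK^J$ is free of finite rank over $Z$, and the following hold.
\begin{enumerate}[\upshape(W1)]
\item The category $\SBim$ acts on $\cC$ by graded $Z$-linear functors. A symmetric polynomial in $R$ acts by its value at $\mathbf c$.
\item There are graded $Z$-linear functors $\mathsf m_J:\cC\to\cC^J$ and $\mathsf s_J:\cC^J\to\cC$ such that $\mathsf s_J\mathsf m_J\simeq B_J$, and $\mathsf m_J\mathsf s_J$ is a sum of $|\Sy_J|$ shifts of the identity.
\item The algebra $\tK^{\lambda'}$ is Morita equivalent to $Z$, and $\tK^\mu=0$ for $\mu\rhd\lambda'$.
\item The module $\QQ(q)\otimes K_0(\cC)$ over the Hecke algebra is simple.
\item The $Z$-algebra $\tK$ is symmetric, with a form of degree $-2d_\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}[References]
For foams, freeness is proved in \cite{MV} and the action is constructed in \cite{Vaz}. The object $B_i$ glues an $H$ to the boundary, and $x_i$ adds a dot on the $i$th boundary facet. The functors $\mathsf m_J$ and $\mathsf s_J$ glue trivalent vertices, and (W2) follows from the circle, digon and square relations. Property (W3) holds by definition. Property (W4) is the main theorem of \cite{Rob} (see also \cite{MPT}) combined with Schur--Weyl duality. The form in (W5) closes a foam and evaluates it \cite{MPT}.

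For KLR algebras, freeness and the categorification of the simple module of highest weight $\lambda'$ are proved in \cite{KK}. This gives (W3), and (W4) by Schur--Weyl duality. The categorified quantum group acts \cite{CL}, and the action factors through the Schur $2$-category of \cite{MSV}. There $\SBim$ is the category of endomorphisms of the weight $(1,\dots,1,0)$, and $\mathsf m_J$, $\mathsf s_J$ are the merge and split ladders \cite{MSV,QR}. Property (W5) is in \cite{SVV}.

In both cases symmetric polynomials commute with all these functors, so their action is read off at the weight $\lambda'$. There the dot migration relations, or the cyclotomic relations, identify the $i$th alphabet with $\{c_r:\lambda_r\geq i\}$. Depending on conventions, one may have to replace every $c_r$ by $-c_r$.
\end{proof}

We replace the action in (W1) by an equivalent strict one. Note that the $x_i$ define central elements of $\tK$.

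\section{Algebraic and geometric tools}

\subsection{Hochschild complexes}
Let $C(\cC)$ be the Hochschild chain complex of $\cC$ relative to $Z$. The inclusion $C(\tK)\subset C(\cC)$ is a quasi-isomorphism, and $C(\tK)\otimes_Z\CC=C(K)$. A graded functor induces a map on Hochschild homology. This map is additive in the functor, and depends only on its isomorphism class up to shift.

For a central element $z$ and a Hochschild $p$-cochain $f$, put
\[
(\iota_zf)(k_1,\dots,k_{p-1})=\sum_{j=0}^{p-1}(-1)^jf(k_1,\dots,k_j,z,k_{j+1},\dots,k_{p-1}).
\]
These operators are odd derivations of the cup product. They anticommute with each other and with the Hochschild differential $\delta$.

\begin{dfn}\label{dfn:HY}
The \emph{$y$-ified Hochschild cohomology} $\HY^*(K)$ is the cohomology of the dg $\CC[\mathbf x,\mathbf y]$-algebra
\[
\cD(K)=\Bigl(C^*(K,K)[\mathbf y],\ \delta+\sum_iy_i\iota_{x_i}\Bigr).
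\]
We define $\cD(\tK)$ and $\HY^*(\tK)$ in the same way, with $Z$-multilinear cochains.
\end{dfn}

Let $\Omega=R\otimes\Lambda[\theta_1,\dots,\theta_n]$, where $\theta_i$ has degree $(2,-1)$. Sending $\theta_i$ to the $1$-chain $1\otimes x_i$ gives a map of dg algebras from $\Omega$ to the Hochschild complex of $R$ with its shuffle product. In this way $\Omega$ acts on $C(\tK)$ and on $C(\cC)$.

We have $\Ext_\Omega(R,R)=\CC[\mathbf x,\mathbf y]$. By the Koszul resolution, if $V$ is a bounded below dg $\Omega$-module, then
\begin{equation}\label{eq:koszul}
\Ext_\Omega(R,V)=H\Bigl(V[\mathbf y],\ d_V+\sum_iy_i\theta_i\Bigr).
\end{equation}
The form of (W5) identifies $C^*(\tK,\tK)$ with $C(\tK)^\vee\{2d_\lambda\}$, and $\iota_{x_i}$ with the transpose of $\theta_i$. Hence, as $Z[\mathbf x,\mathbf y]$-modules,
\begin{equation}\label{eq:HY}
\HY^*(\tK)\simeq\Ext_\Omega\bigl(R,C(\tK)^\vee\bigr)\{2d_\lambda\}.
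\end{equation}
Here and below we ignore a global sign on the $y_i$, since $\mathbf y\mapsto-\mathbf y$ is an automorphism of $\tM$.

\subsection{The derived trace of Soergel bimodules}\label{sec:trace}
The dg category $\Tr$ of \cite{GHW} has an object $\Tr(B)$ for each $B$ in $\SBim$. The complex $\Hom(\Tr B,\Tr B')$ is the Hochschild chain complex of $\SBim$ with coefficients in the bimodule
\[
(G,G')\longmapsto\Hom(G\otimes B,\,B'\otimes G'),
\]
and composition is given by shuffle products. The assignment $B\mapsto\Tr(B)$ is a functor. The category $H^0(\Tr)$ is the usual horizontal trace, in which $\Tr(B\otimes B')\simeq\Tr(B'\otimes B)$. The dg algebra $\cA=\End(\Tr\one)$ is the Hochschild complex of $\SBim$, and it receives the above map from $\Omega$.

\begin{thm}\label{thm:trace}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item \cite[Theorem 1.3]{GHW} The cohomology algebra of $\cA$ is $A=\Omega\rtimes\Sy_n$, where $s_i=1-[\id_{B_i}]$.
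\item \cite{GW,GHW} In the additive idempotent completion of $H^0(\Tr)$, each $\Tr(B)$ is a finite sum of shifts of summands of $\Tr(\one)$. The object $\Tr(B_J)$ is the sum of $[J]!$ copies of $e_J\Tr(\one)$, where $[J]!$ is the product of the quantum factorials of the parts of $J$.
\item \cite{HL} The graded dg algebra $\cA$ is formal, as conjectured in \cite[Conjecture 1.7]{GHW}.
\end{enumerate}
\end{thm}

By (i), the class $[\id_{B_J}]$ equals $|\Sy_J|\,e_J$. By (iii), we can fix a chain of quasi-isomorphisms between $\cA$ and $A$ inducing the identity on cohomology. We use it to identify their derived categories, also after tensoring with $Z$. Left and right $A$-modules are exchanged by the anti-automorphism which fixes $\Omega$ and inverts permutations.

Let $\cI\subset\SBim$ be the category of summands of finite sums of shifts of objects $G\otimes B_{\lambda'}\otimes G'$. It is a two-sided ideal.

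\begin{lem}\label{lem:ideal}
If $B$ is in $\cI$, then $\Tr(B)$ is a sum of shifts of summands of $e\Tr(\one)$.
\end{lem}

\begin{proof}
The indecomposable summands of $\Tr(\one)$ are indexed by the partitions $\nu$. The graded multiplicity of the $\nu$th summand in $\Tr(B)$ defines a trace function on the Hecke algebra. On $[B_J]$ it takes the value $[J]!\dim e_JS^\nu$, and so does the irreducible character deforming $S^\nu$. The matrix $(\dim e_\mu S^\nu)$ is invertible, so the $[B_J]$ span the cocenter over $\QQ(q)$ and the two trace functions agree. Unless $\nu\unlhd\lambda$, the element $[B_{\lambda'}]$ acts by zero in the $\nu$th representation, so this character vanishes on $G\otimes B_{\lambda'}\otimes G'$. The multiplicity then vanishes on its summands too.
\end{proof}

The chain of quasi-isomorphisms need not respect the maps from $\Omega$. The next lemma shows that this does not matter to us.

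\begin{lem}\label{lem:y}
If a right dg $\cA\otimes Z$-module $V$ corresponds to the dg $A\otimes Z$-module $V'$, then $\Ext_\Omega(R,V)\simeq\Ext_\Omega(R,V')$ as $Z[\mathbf x,\mathbf y]$-modules.
\end{lem}

\begin{proof}
Let $A^0=R\rtimes\Sy_n$ and $A^{-1}=\bigoplus_j\theta_jA^0$ be the parts of $A$ of cohomological degree $0$ and $-1$. Since $A$ is free over $\Omega$ with basis $\Sy_n$, the functor $-\ot_\Omega\cA$ sends the triangle $\tau_{\leq-1}\Omega\to\Omega\to R$ to the triangle $\tau_{\leq-1}\cA\to\cA\to A^0$. Hence $\Ext_\Omega(R,V)=\Ext_\cA(A^0,V)$, and $\CC[\mathbf x,\mathbf y]$ acts through $\Ext_\cA(A^0,A^0)$. The second triangle gives
\[
\Ext^0_\cA(A^0,A^0)=A^0,\qquad\Ext^2_\cA(A^0,A^0)=\Hom_{A^0}(A^{-1},A^0).
\]
Here $x_i$ goes to $x_i$, and $y_i$ goes to the map $\theta_j\mapsto\delta_{ij}$. This description does not involve the map from $\Omega$, and it is preserved by quasi-isomorphisms inducing the identity of $A$. It applies equally to $A$ and $V'$.
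\end{proof}

\subsection{Some facts about the isospectral Hilbert scheme}\label{sec:hilb}
Let $H_\lambda$ be the open subset of the Hilbert scheme of $n$ points in $\CC^2$ formed by the ideals $I\subset\CC[x,y]$ such that the monomials $x^{r-1}y^s$, $0\leq s<\lambda_r$, are a basis modulo $I$. It contains one monomial ideal $I_\lambda$. Let $\cP\subset\CC(\mathbf x,\mathbf y)$ be the ring generated by $\CC[\mathbf x,\mathbf y]$ and the $\Delta/\Delta_\lambda$ with $\Delta$ alternating, and let $\cO=\cP^{\Sy_n}$. In this subsection, \emph{bidegree} means ($x$-degree, $y$-degree).

\begin{thm}[Haiman \cite{Hai98,Hai01}; see also \cite{ES} for (iii)]\label{thm:haiman}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item The variety $H_\lambda$ is smooth of dimension $2n$ and equals $\Spec\cO$. The part of the isospectral Hilbert scheme lying over it is $\Spec\cP$.
\item The ring $\cP$ is Cohen--Macaulay, and projective of rank $n!$ over $\cO$. Its fiber at $I_\lambda$ is the Garsia--Haiman ring, whose bigraded character is $\widetilde H_\lambda$.
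\item The cotangent space at $I_\lambda$ has a basis with two vectors for each box of $\lambda$, of bidegrees $(-\mathrm{leg},\mathrm{arm}+1)$ and $(\mathrm{leg}+1,-\mathrm{arm})$.
\end{enumerate}
\end{thm}

The points of $H_\lambda$ fixed by the scaling of $y$ are the ideals $\bigoplus_sp_s(x)\CC[x]y^s$, where $p_s$ is monic of degree $\lambda'_{s+1}$ and $p_{s+1}$ divides $p_s$. They form an affine space of dimension $N$. We embed its ring of functions $Z_0$ in $Z$ by setting $p_s=\prod_{\lambda_r>s}(x-c_r)$.

Let $\cO^+$ and $\cO^-$ be the quotients of $\cO$ by the ideals generated by the elements of negative and of positive $y$-degree respectively. They are smooth \cite{BB}, and their part of $y$-degree $0$ is $Z_0$. Each of them is connected and positively graded for a suitable combination of the two degrees, so each is a polynomial ring. By (iii), $\cO^-$ has dimension $n$ and
\[
\cO^+=Z_0[\mathbf u],
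\]
where $\mathbf u$ consists of one variable of bidegree $(-\mathrm{leg},\mathrm{arm}+1)$ for each box. Let $U=\Spec\CC[\mathbf u]\subset H_\lambda$ be the fiber of $\Spec\cO^+$ over the origin of $\Spec Z_0$.

\begin{lem}\label{lem:ring}
The ring $\tM$ is well defined and isomorphic to $Z\otimes_{Z_0}\cO^+\otimes_\cO\cP$. In particular it is free of rank $n!$ over $Z[\mathbf u]$, and $M=\CC[\mathbf u]\otimes_\cO\cP$.
\end{lem}

\begin{proof}
Fix a coloring $\kappa$, and let $v_\kappa$ be the product over the colors of the Vandermonde determinants in the $y_i$ of that color. It divides $\ev(\Delta)_\kappa$ for every alternating $\Delta$. By column operations we may replace $x_i^{r-1}$ by $\prod_{r'<r}(x_i-c_{r'})$ in $\Delta_\lambda$. The matrix then becomes block triangular, so $\ev(\Delta_\lambda)_\kappa\in F^\times v_\kappa$. Thus $\ev$ extends to a map $\cP\to\prod_\kappa F[\mathbf y]$.

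This map preserves the $y$-degree, so it kills the elements of negative $y$-degree. An element of $\cO$ of $y$-degree $0$ is sent to its value at $\mathbf y=0$, that is, at the ideal $\bigcap_r(x-c_r,y^{\lambda_r})$. This is the chosen embedding of $Z_0$. So we obtain a surjection
\[
Z\otimes_{Z_0}\cO^+\otimes_\cO\cP\longrightarrow\tM,
\]
whose source is free of rank $n!$ over $Z[\mathbf u]$.

The $x_i$ separate the colorings, so $F\otimes_Z\tM=\prod_\kappa F[\mathbf y]$. Taking invariants gives a surjection $F[\mathbf u]\to F[\mathbf y]^{\Sy_\lambda}$, which is an isomorphism because both rings are domains of dimension $n$. Over this ring, $\prod_\kappa F[\mathbf y]$ has rank $n!$. Hence the kernel of the displayed surjection has rank $0$, and it vanishes.
\end{proof}

It follows that each $y$-homogeneous piece of $\tM$ is free of finite rank over $Z$. The piece of $y$-degree $0$ is generated as a ring by the $x_i$ and the $c_r$.

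\begin{exa}\label{exa:rect}
Let $\lambda=(k^N)$. Consider the ideals $(p(x),f(x,y))$, where $p$ is monic of degree $N$, and $f$ is monic of degree $k$ in $y$ and has degree less than $N$ in $x$. They form a closed subvariety of $H_\lambda$. It is an affine space of dimension $N+n$ whose coordinates have non-negative $y$-degree, so it equals $\Spec\cO^+$. Hence $U$ consists of the ideals $(x^N,f)$. Moreover $\tM$ is generated over $Z[\mathbf x,\mathbf y]$ by the coefficients of the interpolation polynomial $f$ defined by $f(c_r,y)=\prod_{\kappa(i)=r}(y-y_i)$.

For $\epsilon=(+,+,+)$, the algebra $K$ is the cohomology ring of the flag manifold of $\CC^3$. We find $M=K[u_0,u_1,u_2]$ and $y_i=u_0+u_1x_i+u_2x_i^2$. In this case $Y$ is the classical complex computing the Hochschild cohomology of a complete intersection.
\end{exa}

Let $L$ be the set of ideals supported on the line $y=0$. By Brian\c con's theorem \cite{Bri}, its irreducible components $L_\nu$ are indexed by the partitions of $n$ and have dimension $n$. A general point of $L_\nu$ is an ideal $\bigcap_i(x-g_i(y),y^{\nu_i})$ with distinct $g_i(0)$. The following argument is essentially Haiman's.

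\begin{lem}\label{lem:Py}
The sequence $\mathbf y$ is regular on $\cP$, and the quotient $\cP/(\mathbf y)$ is Cohen--Macaulay. Its stalk at the generic point of a component $L_\nu$ meeting $H_\lambda$ is the permutation representation on $\Sy_n/\Sy_\nu$ over the function field of $L_\nu$. All its types dominate $\lambda$, and $\Hom_{\Sy_n}(S^\lambda,\cP/(\mathbf y))$ is a free $\cO^-$-module of rank one.
\end{lem}

\begin{proof}
The first sentence holds because $\cP$ is Cohen--Macaulay of dimension $2n$ and $L$ has dimension $n$.

Over a general point of $L_\nu$, the isospectral scheme is locally the product of the isospectral schemes of $\nu_i$ points \cite[Lemma 3.3.1]{Hai01}. Over the ideals $(x-g(y),f(y))$ of colength $m$, the isospectral scheme is the affine space with coordinates $y_1,\dots,y_m$ and the $m$ coefficients of $g$. So the equations $\mathbf y=0$ define, generically, a reduced cover of $L_\nu$ with fiber $\Sy_n/\Sy_\nu$.

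For $I$ in $H_\lambda$, the space $\CC[x,y]/(I+(y^j))$ has dimension at most $\lambda'_1+\dots+\lambda'_j$. For a general $I$ in $L_\nu$ it has dimension $\nu'_1+\dots+\nu'_j$. Hence $L_\nu$ meets $H_\lambda$ only if $\nu\unrhd\lambda$. The types of $\CC[\Sy_n/\Sy_\nu]$ dominate $\nu$, and $\nu$ occurs once. A Cohen--Macaulay module embeds in the sum of its generic stalks, so all types of $\cP/(\mathbf y)$ dominate $\lambda$. For the same reason, the multiplicity module of $S^\lambda$ is a maximal Cohen--Macaulay module of rank one on the reduced variety $L_\lambda\cap H_\lambda$.

It remains to see that this variety is the affine space $\Spec\cO^-$. The symmetric polynomials in $\mathbf y$ of positive degree vanish on $\Spec\cO^-$, which has dimension $n$. So it equals $L_\nu\cap H_\lambda$ for some $\nu\unrhd\lambda$. It contains the ideals $\bigcap_r(x-c_r,y^{\lambda_r})$ with distinct $c_r$, so $\nu$ refines $\lambda$. Therefore $\nu=\lambda$.
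\end{proof}

\begin{prop}\label{prop:types}
All types of $H(Y)=\Tor^{\CC[\mathbf y]}(M,\CC)$ dominate $\lambda$, and $S^\lambda$ occurs exactly once. All types of $\Ext_R(\CC,M)$ are dominated by $\lambda$.
\end{prop}

\begin{proof}
Since $\cP$ is flat over $\cO$ and $\mathbf y$ is regular on $\cP$, we have
\begin{equation}\label{eq:tor}
H(Y)=\Tor^\cO\bigl(\cP/(\mathbf y),\CC[\mathbf u]\bigr).
\end{equation}
By lemma~\ref{lem:Py} its types dominate $\lambda$, and the multiplicity space of $S^\lambda$ is $\Tor^\cO(\cO^-,\CC[\mathbf u])$. The varieties $\Spec\cO^-$ and $U$ are smooth of complementary dimensions, and $\cO^-\otimes_\cO\CC[\mathbf u]=\CC$. So they meet transversally in one point, and this space is a line.

Exchanging $x$ and $y$ in lemma~\ref{lem:Py}, we see that $\mathbf x$ is regular on $\cP$ and that the types of $\cP/(\mathbf x)$ dominate $\lambda'$. The same then holds for the types of $\Tor^R(M,\CC)=\Tor^\cO(\cP/(\mathbf x),\CC[\mathbf u])$. By self-duality of the Koszul complex, $\Ext_R(\CC,M)$ is this representation twisted by the sign.
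\end{proof}

\section{Hochschild homology of $K^\epsilon$}

Let $X_K$ be the dg $A\otimes Z$-module corresponding to $C(\cC)$, on which $\cA$ acts by shuffle products. Let $\tY=\tM\otimes\Lambda[\xi_1,\dots,\xi_n]$ be the Koszul complex of $\mathbf y$ on $\tM$. It is a dg $A\otimes Z$-module, with $\theta_i$ acting as $\partial/\partial\xi_i$. Put $X_M=\tY^\vee$.

\begin{thm}\label{thm:iso}
In the derived category of $A\otimes Z$ we have $X_K\simeq X_M\{2d_\lambda\}$. Moreover $\HY^*(\tK)\simeq\tM$ as bigraded $Z[\mathbf x,\mathbf y]$-algebras.
\end{thm}

The proof rests on the following characterization.

\begin{dfn}\label{dfn:standard}
A dg $A\otimes Z$-module $X$ is \emph{standard} if:
\begin{enumerate}[(S1)]
\item the $Z$-module $eH(X)$ is free of rank one, and $H(X)$ has no type $\nu\lhd\lambda$;
\item the symmetric polynomials in $R$ act on $H(X)$ by their values at $\mathbf c$;
\item the map $Ae\ot_{eAe}eX\to X$ is a quasi-isomorphism.
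\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:unique}
Two standard modules are isomorphic up to shifts of the two gradings.
\end{lem}

\begin{proof}
By (S3), $X$ is determined by the dg $eAe\otimes Z$-module $eX$. This algebra lies in non-positive degrees, and $eX$ has cohomology in a single degree $t$. By truncation $eX\simeq eH^t(X)$. So, up to shifts, $X$ is determined by the character $\varphi:eA^0e\to Z$ through which $eA^0e$ acts on $eH^t(X)$.

Consider the $A^0\otimes F$-submodule of $F\otimes_ZH^t(X)$ generated by $eH^t(X)$. It is finite dimensional by (S2). Let $S$ be a simple quotient of it. Then $eS$ is a line on which $eA^0e$ acts by $\varphi$. By (S2) and Clifford theory, $S$ is induced from a module over $R\rtimes\Sy_\lambda$ on which $R$ acts by evaluation at $\mathbf c$, and $\Sy_\lambda$ acts by an irreducible representation $S^{\nu_1}\otimes\dots\otimes S^{\nu_N}$. The union of the partitions $\nu_r$ is a type of $S$, and it refines $\lambda$. By (S1) it equals $\lambda$. Hence the representation of $\Sy_\lambda$ is trivial, and $S$ and $\varphi$ do not depend on $X$.
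\end{proof}

\subsection{Webs and traces}\label{sec:foamside}

\begin{lem}\label{lem:transfer}
The functor $\mathsf s_J$ induces graded isomorphisms $\HH_*(\tK^J)\simeq e_J\HH_*(\tK)$ and $\HH_*(K^J)\simeq e_J\HH_*(K)$.
\end{lem}

\begin{proof}
By (W2), the map induced by $\mathsf m_J\mathsf s_J$ is multiplication by $|\Sy_J|$. The map induced by $\mathsf s_J\mathsf m_J\simeq B_J$ is the action of $[\id_{B_J}]=|\Sy_J|\,e_J$. The same holds modulo the $c_r$.
\end{proof}

\begin{lem}\label{lem:projector}
There are a complex $P$ of objects of $\cI$, in degrees $\leq0$, and a map $P\to\one$ whose cone $Q$ has the following properties. The complex $\Hom(B,Q)$ is acyclic for every $B$ in $\cI$, and the complex $Qv$ is contractible for every $v$ in $\cC$.
\end{lem}

\begin{proof}
Let $G$ be the sum of the finitely many indecomposable objects of $\cI$, up to shift. The algebra $\End(G)$ and its module $\Hom(G,\one)$ are finite over $R$. So this module has a resolution by finitely generated graded projective modules. Such a resolution is $\Hom(G,P)$ for a complex $P\to\one$ as required, and the first property holds.

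Let $B$ be in $\cI$. Then $Q\otimes B$ is a bounded above complex in $\cI$. If $B^\dagger$ is the dual of $B$, then $\Hom(G,Q\otimes B)=\Hom(G\otimes B^\dagger,Q)$ is acyclic. Hence $Q\otimes B$ is contractible.

The classes of the summands of the objects $Bv$, with $B$ in $\cI$ and $v$ in $\cC$, span a submodule of $K_0(\cC)$ over the Hecke algebra. It is non-zero by (W2) and (W3). By (W4), every indecomposable object of $\cC$ is therefore such a summand. This gives the second property.
\end{proof}

\begin{prop}\label{prop:XK}
The module $X_K$ is standard.
\end{prop}

\begin{proof}
By lemma~\ref{lem:transfer} and (W3), we have $eH(X_K)=Z$, and $e_{\nu'}H(X_K)=0$ for $\nu\lhd\lambda$. This is (S1). Property (S2) follows from (W1). We prove (S3).

For $B$ in $\SBim$, let $\chi(B)$ be the Hochschild chain complex of $\cC$, relative to $Z$, with coefficients in $(v,v')\mapsto\Hom(v,Bv')$. Thus $\chi(\one)=C(\cC)$. Two morphisms $G\otimes B\to B'\otimes G'$ and $v\to Bv'$ give a composite $Gv\to GBv'\to B'G'v'$. Together with the shuffle product, this defines chain maps
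\[
\Hom(\Tr B,\Tr B')\otimes\chi(B)\longrightarrow\chi(B').
\]
This is the formula which defines composition in $\Tr$, and the associativity of shuffles makes $\chi$ a dg functor on $\Tr$.

Put $T(B)=\Hom(\Tr\one,\Tr B)$, a right $\cA$-module. The natural map
\begin{equation}\label{eq:chi}
T(B)\ot_\cA C(\cC)\longrightarrow\chi(B)
\end{equation}
is a quasi-isomorphism for $B=\one$, and hence for every $B$ by theorem~\ref{thm:trace}(ii). We extend $T$ and $\chi$ to bounded above complexes by totalization. If the tensor product is computed with the bar resolution, the map \eqref{eq:chi} is strictly natural in $B$. All the double complexes involved are bounded above in both directions, so \eqref{eq:chi} remains a quasi-isomorphism.

We obtain a triangle of right modules $T(P)\to\cA\to T(Q)$, which we transport to $A$. It has three properties.
\begin{enumerate}[(a)]
\item By lemma~\ref{lem:ideal}, $T(P)$ has an exhaustive increasing filtration whose subquotients are quasi-isomorphic to sums of shifts of summands of $eA$.
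\item We have $T(Q)e\simeq0$. Indeed, the complexes $\Hom(G\otimes B_{\lambda'},Q\otimes G')$ are acyclic by duality and lemma~\ref{lem:projector}. So $\Hom(\Tr B_{\lambda'},\Tr Q)$ is acyclic. By theorem~\ref{thm:trace}(ii) it is a sum of $[\lambda']!$ copies of $T(Q)e$.
\item We have $T(Q)\ot_AX_K\simeq\chi(Q)\simeq0$, because every $Qv'$ is contractible.
\end{enumerate}
Let $X'$ be the cone of $Ae\ot_{eAe}eX_K\to X_K$. Since $eX'\simeq0$, property (a) gives $T(P)\ot_AX'\simeq0$. Properties (b) and (c) give $T(Q)\ot_AX'\simeq0$. The triangle now shows that $X'\simeq0$.
\end{proof}

\subsection{The Koszul complex}\label{sec:model}

\begin{prop}\label{prop:XM}
The module $X_M$ is standard.
\end{prop}

\begin{proof}
We have
\[
X_M=\Bigl(\Lambda[\theta_1,\dots,\theta_n]\otimes\tM^\vee,\ \sum_i\theta_iy_i\Bigr).
\]
This is a complex of graded free $Z$-modules of finite rank in degrees $\leq0$, and its reduction modulo the $c_r$ is $Y^*$. Consider the multiplicity complex of $S^\nu$ in $X_M$. By proposition~\ref{prop:types}, its reduction is acyclic if $\nu\lhd\lambda$, and has one-dimensional cohomology if $\nu=\lambda$. So its minimal model over $Z$ is $0$ in the first case and a shift of $Z$ in the second. This proves (S1). Property (S2) holds by the definition of $\tM$.

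For (S3), let $\nu$ be a partition not dominated by $\lambda$, and regard $S^\nu$ as an $A$-module killed by the $x_i$ and the $\theta_i$. The filtration by $y$-degree shows that $X_M$ is semi-free over $\Lambda[\theta_1,\dots,\theta_n]$. Hence
\[
S^\nu\ot_AX_M\simeq S^\nu\otimes_{\Sy_n}\bigl(\CC\ot_R\tM^\vee\bigr).
\]
We compute the right-hand side with the Koszul resolution over $R$. In each $y$-degree it is a finite complex of graded free $Z$-modules of finite rank. Modulo the $c_r$, its cohomology is dual to the multiplicity space of $S^\nu$ in $\Ext_R(\CC,M)$, which is zero by proposition~\ref{prop:types}. Therefore $S^\nu\ot_AX_M\simeq0$.

Let $X'$ be the cone of $Ae\ot_{eAe}eX_M\to X_M$. Then $eX'\simeq0$. For $\nu$ as above we also have $S^\nu\ot_AX'\simeq0$, because $S^\nu e=0$. By (S1) and the bar resolution, the cohomology of $X'$ is bounded above, and each cohomology group has $q$-degrees bounded below.

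Suppose that $X'\not\simeq0$, and let $V$ be its top cohomology group. Then $S^\nu\otimes_{A^0}V=0$ for $\nu$ as above. So all types of $V/(\mathbf x)V$ are dominated by $\lambda$. But $eV=0$, so $V/(\mathbf x)V=0$. The graded Nakayama lemma gives $V=0$, a contradiction.
\end{proof}

\subsection{Finding the product}

\begin{proof}[Proof of theorem~\ref{thm:iso}]
By propositions~\ref{prop:XK} and~\ref{prop:XM} and lemma~\ref{lem:unique}, the modules $X_K$ and $X_M$ agree up to shifts. Both have their top cohomology in degree $0$, so $X_K\simeq X_M\{d\}$ for some integer $d$.

By \eqref{eq:koszul}, $\Ext_\Omega(R,\tY)$ is the Koszul homology of the regular sequence $(y_i+y_i')_i$ on $\tM[\mathbf y']$, and so it equals $\tM$. We dualize the isomorphism above and apply \eqref{eq:HY} and lemma~\ref{lem:y}. This gives an isomorphism of $Z[\mathbf x,\mathbf y]$-modules
\[
\psi:\HY^*(\tK)\longrightarrow\tM\{2d_\lambda-d\}.
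\]

The module $\tM$ is torsion-free over $Z$, and $F\otimes_Z\tM$ is a quotient ring of $F[\mathbf x,\mathbf y]$. Hence every $Z[\mathbf x,\mathbf y]$-linear endomorphism of $\tM$ is multiplication by its value at $1$. Left multiplication by an element $h$ of $\HY^*(\tK)$ is $Z[\mathbf x,\mathbf y]$-linear. So there is a unique $\mu(h)$ in $\tM$ such that
\[
\psi(hh')=\mu(h)\,\psi(h')\qquad\text{for all }h'.
\]
The map $\mu$ is a homomorphism of bigraded $Z[\mathbf x,\mathbf y]$-algebras.

Since $\psi(h)=\mu(h)\psi(1)$ and $\psi$ is onto, $\psi(1)$ is a homogeneous unit of $\tM$, of $y$-degree $0$. The part of $\tM$ of $y$-degree $0$ is generated by elements of positive $q$-degree, so $\psi(1)$ is a non-zero scalar. Therefore $d=2d_\lambda$ and $\mu$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of the main theorem]
Applying $-\ot_Z\CC$ to theorem~\ref{thm:iso} gives an isomorphism of $\Sy_n$-modules $\HH_i(K)^*\simeq H^i(Y)\{-2d_\lambda\}$. Together with lemma~\ref{lem:transfer}, this proves (1).

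The complex $\cD(\tK)$ and its cohomology $\tM$ are free over the polynomial ring $Z$. So the cohomology algebra of $\cD(K)=\cD(\tK)\otimes_Z\CC$ is $\tM\otimes_Z\CC=M$. This proves (2).

The sequence $\mathbf y$ is central and regular in $\cD(K)$, with quotient $C^*(K,K)$. Hence the dg algebra $\cD(K)\otimes\Lambda[\xi_1,\dots,\xi_n]$, with $d\xi_i=y_i$, has cohomology algebra $\HH^*(K)$. We filter it by the degree in the $\xi_i$. By (2), the resulting multiplicative spectral sequence has $E_1=Y$ and $E_2=H^*(Y)$. By (1) and (W5), the spaces $\HH^i(K)$ and $H^i(Y)$ have the same finite dimension. So the spectral sequence degenerates at $E_2$, which gives the filtration in (3).

Since $H^*(Y)$ is a finite $M$-module, $\HH^*(K)$ is a finite module over its subalgebra $M/(\mathbf y)$. It is therefore finitely generated, of Krull dimension $\dim(U\cap L)$. All the variables $\mathbf u$ have $x$-degree $\leq0$. So on $U$ the symmetric polynomials in $\mathbf y$ depend only on the $\lambda_1$ variables with $\mathrm{leg}=0$. These variables are coordinates on the set of ideals of $U$ fixed by the scaling of $x$. Such an ideal lies in $L$ only if it is monomial. Hence $U\cap L$ is the set where these $\lambda_1$ variables vanish, and its dimension is $n-\lambda_1$.
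\end{proof}

\subsection{The growth of the dimensions}
Let $\mathrm{hook}=\mathrm{arm}+\mathrm{leg}+1$. The variable of $\mathbf u$ attached to a box has cohomological degree $2(\mathrm{arm}+1)$ and $q$-degree $-2\,\mathrm{hook}$. Since $e_JH^*(Y)$ is a finite $\CC[\mathbf u]$-module, part~(1) of the main theorem gives the following.

\begin{cor}
For all $\lambda$ and $J$, the series
\[
\prod_{\text{boxes of }\lambda}\bigl(1-q^{2\,\mathrm{hook}}\,t^{2(\mathrm{arm}+1)}\bigr)\cdot\sum_{i\geq0}t^i\dim_q\HH_i(K^J_\lambda)
\]
is a Laurent polynomial.
\end{cor}

\begin{cor}\label{cor:growth}
Let $\epsilon$ be admissible, with $a$ signs of one kind and $b\leq a$ of the other. The pole of $\sum_i\dim\HH_i(K^\epsilon)\,t^i$ at $t=1$ has order $\frac23(a-b)+\lfloor\frac32b\rfloor$.
\end{cor}

\begin{proof}
Reversing all orientations if necessary, we may assume that $b$ counts the minus signs. Then $3k=a+2b$ and $b\leq k$. Put $l=a+b=3k-b$. The order of the pole is the dimension of the support of the $\CC[\mathbf u]$-module $e_JH^*(Y)$. By \eqref{eq:tor}, this support is the intersection of $U$ with the support of $e_J(\cP/(\mathbf y))$.

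By lemma~\ref{lem:Py}, the latter support is the union of the $L_\nu\cap H_\lambda$ such that $e_J\CC[\Sy_n/\Sy_\nu]\neq0$. This condition means $\nu\unlhd(l,b)$, that is, $\nu_1\leq l$. The union of these $L_\nu$ is the set of ideals containing $y^l$. Indeed, that set is the zero locus of a section of a vector bundle of rank $n$, and it lies in $L$. So it is a union of components of $L$, and the general point of $L_\nu$ contains $y^l$ if and only if $\nu_1\leq l$.

By example~\ref{exa:rect}, it remains to find the ideals $(x^3,f)$ containing $y^l$. We must have $f=y^k+x\alpha(y)+x^2\beta(y)$, with $\alpha$ and $\beta$ of degree less than $k$. Then, modulo $x^3$,
\[
\frac{y^l}{f}=y^{2k-b}-x\,y^{k-b}\alpha+x^2\,y^{-b}\bigl(\alpha^2-y^k\beta\bigr).
\]
Since $b\leq k$, this is a polynomial if and only if $y^{\lceil b/2\rceil}$ divides $\alpha$. The dimension is therefore $2k-\lceil b/2\rceil$, which is the stated number.
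\end{proof}

\begin{req}
The main theorem describes $\HH_*(K^\epsilon)$ and $\HH_*(K^{-\epsilon})$ by means of different Hilbert schemes, so their agreement is a test. If there are more minus signs than plus signs, then $b>k$. The last formula is then a polynomial if and only if $y^{\lceil k/2\rceil}$ divides $\alpha$ and $\beta\equiv\alpha^2y^{-k}$ modulo $y^{b-k}$. This gives the dimension $l-\lceil k/2\rceil=\frac23(b-a)+\lfloor\frac32a\rfloor$, as it should.
\end{req}

\subsection{Further questions}
We have determined the product on $\HY^*(K)$ exactly, but the product on $\HH^*(K)$ only up to a filtration, and only for $J=(1,\dots,1)$. The filtration would split if $\cD(K)$ were formal as an algebra over $\CC[\mathbf y]$. We do not know whether it is.

Each group $\HH_i(K^J_\lambda)$ is now the homology of an explicit finite dimensional complex, but we have no closed formula for its dimension. For $\lambda=(1^n)$, such a formula would give the rational Betti numbers of the free loop spaces of all partial flag manifolds of $\CC^n$.

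\end{document}
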